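\documentclass[10pt]{article}
\usepackage{mathptmx,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{rem}{Remark}

\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\dv}{div}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbf{R}}\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}\newcommand{\F}{\mathbf{F}}
\newcommand{\Hy}{\mathbf{H}}
\newcommand{\Lp}{\mathcal{L}_p}
\newcommand{\cS}{\mathcal{S}}\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fp}{\mathfrak{p}}
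\newcommand{\fg}{\mathfrak{g}}\newcommand{\fk}{\mathfrak{k}}

\begin{document}

\title{\textbf{Primitive geodesic lengths and \\ local rigidity in higher rank}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent In this article, we study whether a closed, irreducible, locally symmetric manifold of non-compact type and higher rank is determined among all Riemannian metrics by its unmarked primitive length spectrum. We prove that the answer is yes locally: a nearby metric with the same primitive length spectrum is isometric to the locally symmetric one. The reason is that every small perturbation, other than a rescaling of the factors, produces two short, freely homotopic closed geodesics of different lengths. It follows that every nearby metric without conjugate points is locally symmetric. We also prove that the answer can be no globally, by constructing two non-isometric, locally symmetric metrics on a single manifold with the same primitive length spectrum. We end with the global questions that remain.
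\end{abstract}

\section{Introduction}

The lengths of the closed geodesics are among the most basic invariants of a Riemannian manifold. They do not determine the metric in general, as the examples of Vign\'eras \cite{Vigneras} and Sunada \cite{Sunada} show. Still, one expects them to distinguish a locally symmetric metric from the metrics around it. We work with the following invariant, in the form used by Lafont--McReynolds \cite{LM}.

\begin{defn}
Let $(M,g)$ be a closed Riemannian manifold. A non-trivial conjugacy class $[\gamma]$ in $\pi_1(M)$ is \textbf{primitive} if $\gamma$ is not a proper power. Write $L_{[\gamma]}$ for the set of lengths of the closed geodesics that represent $[\gamma]$. The \textbf{primitive length spectrum} $\Lp(M,g)$ is the union, as a multiset, of the sets $L_{[\gamma]}$ over all primitive classes.
\end{defn}

The spectrum is unmarked: it does not record which class a length came from. Lafont--McReynolds \cite[\S 5.1]{LM} list as open the problem of whether it determines a higher rank, locally symmetric manifold in the space of Riemannian metrics. They describe the local version as a folklore conjecture, and they propose an approach through arithmetic progressions of lengths. We prove the local version, by a different method.

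Throughout, $(M,g_0)$ is a closed, locally symmetric manifold of non-compact type and of rank at least two. We assume that it is \textbf{irreducible}, meaning that no finite cover is a Riemannian product. Metrics are smooth unless we say otherwise.

\begin{thm}\label{Main}
There are an integer $k$ and a $C^k$--neighborhood of $g_0$, in the space of all Riemannian metrics on $M$, in which every metric $g$ with $\Lp(M,g)=\Lp(M,g_0)$ is isometric to $g_0$.
\end{thm}

Nothing is assumed about the curvature or the volume of $g$. The closest earlier results that we know of are in negative curvature. Guillarmou--Lefeuvre \cite{GL} proved local rigidity of the marked length spectrum. DeWitt--Durham--Marshall Reber--O'Hare \cite{DDMO} proved local rigidity of the unmarked spectrum at metrics whose distinct lengths are exponentially separated, which includes hyperbolic manifolds of dimension at least three. Humbert \cite{Humbert} treated hyperbolic surfaces. For the Laplace spectrum, which is a different invariant, see \cite{GSS} and \cite{Sharafutdinov}.

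The methods of \cite{DDMO}, \cite{GL} and \cite{Humbert} require an Anosov geodesic flow, and two new difficulties arise in higher rank. First, closed geodesics come in families, and most members of a family do not survive a perturbation. Second, a length is now the square root of a quadratic form in logarithms of algebraic numbers, and no exponential separation is known for such numbers. We use the first difficulty to avoid the second.

\subsection{Splitting closed geodesics}

The \textbf{Lipschitz distance} between two metrics on $M$ is the infimum of $\log\lambda$ over the $\lambda$--bi-Lipschitz maps between them that are homotopic to the identity. By Arzel\`a--Ascoli, metrics at distance zero are isometric. Let $\cS$ be the compact set of $g_0$--parallel metrics $\bar g$ with $g_0/2\leq\bar g\leq 2g_0$. These are obtained by rescaling the factors of the universal cover. They are locally symmetric and have the same geodesics as $g_0$. We write $\epsilon(g)$ for the Lipschitz distance from $g$ to $\cS$.

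For a metric in $\cS$, each set $L_{[\gamma]}$ is a single point. Our main result says that no other nearby metric has this property, and that the failure occurs at short lengths.

\begin{thm}\label{Split}
For every $\kappa>0$, there are an integer $k$ and a $C^k$--neighborhood $\mathcal U$ of $g_0$ with the following property. If $g\in\mathcal U$ and $\epsilon(g)>0$, then some primitive class contains two closed $g$--geodesics of different lengths, both at most $\kappa\log(1/\epsilon(g))$.
\end{thm}

The proof occupies Sections \ref{PerturbSec}--\ref{ProofSec}. Theorem \ref{Main} follows from it by counting.

\begin{proof}[Proof of Theorem \ref{Main}]
Let $N(T)$ be the number of primitive classes of $g_0$--length at most $T$, and fix $C_1$ so that $N(T+1)+1\leq e^{C_1T}$ for $T\geq1$. We apply Theorem \ref{Split} with $\kappa=1/(2C_1)$. Let $g$ be close to $g_0$, with $\Lp(M,g)=\Lp(M,g_0)$. Set $\epsilon=\epsilon(g)$, and choose $\bar g\in\cS$ at distance $\epsilon$ from $g$. Write $m_g(\gamma)$ for the least $g$--length of a loop in the class $[\gamma]$. This number belongs to $L_{[\gamma]}$.

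We first compare $\bar g$ with $g_0$. By Corollary \ref{Dense} below, there are primitive closed $g_0$--geodesics $\gamma_1,\dots,\gamma_q$, with unit tangent vectors $v_1,\dots,v_q$, such that a parallel symmetric $2$--tensor $h$ is determined by the numbers $h(v_i,v_i)$. Each $m_g(\gamma_i)$ lies in the discrete set $\Lp(M,g_0)$ and is close to $m_{g_0}(\gamma_i)$, so the two are equal. On the other hand,
\[ m_{\bar g}(\gamma_i)=\bar g(v_i,v_i)^{1/2}\,m_{g_0}(\gamma_i),\qquad m_{\bar g}(\gamma_i)=(1+O(\epsilon))\,m_g(\gamma_i). \]
Hence $\bar g-g_0=O(\epsilon)$, and the Lipschitz distance from $g$ to $g_0$ is $O(\epsilon)$. If $\epsilon=0$, we are done.

Suppose that $\epsilon>0$, and set $T_0=\kappa\log(1/\epsilon)$. Since $e^{-C_1T_0}=\epsilon^{1/2}$, there is a $T\in[T_0,T_0+1]$ such that $\Lp(M,g_0)$ misses the interval $(T,T+\epsilon^{1/2})$. Thus $\Lp(M,g_0)$ has exactly $N(T)$ elements below $T+\epsilon^{1/2}$. Each of the corresponding $N(T)$ classes satisfies $m_g(\gamma)\leq T+O(\epsilon T)<T+\epsilon^{1/2}$. By Theorem \ref{Split}, some primitive class contributes two lengths below $T_0$ to $\Lp(M,g)$. So $\Lp(M,g)$ has at least $N(T)+1$ elements below $T+\epsilon^{1/2}$, which is a contradiction.
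\end{proof}

By the rigidity theorem of Gromov and Eberlein (see \cite{BGS} and \cite{Eberlein}), every non-positively curved metric on $M$ is locally symmetric. In view of the theorem of Burago--Ivanov \cite{BI} on tori, it is natural to ask whether the absence of conjugate points is enough. Without conjugate points, all geodesics in the universal cover are minimizing, so freely homotopic closed geodesics have equal lengths. Theorem \ref{Split} therefore answers this question locally.

\begin{cor}\label{NoConj}
For some $k$, every metric without conjugate points that is sufficiently $C^k$--close to $g_0$ is locally symmetric.
\end{cor}

To prove Theorem \ref{Split}, we write the metric as $\bar g+f$. If no short class splits, then $f$ has almost the same integral over any two short, parallel closed geodesics (Section \ref{PerturbSec}). By sliding one of them far across its flat and using exponential mixing, we deduce that the variance of $f$ along the geodesic flow is very small (Section \ref{VarSec}). Finally, this variance controls a Sobolev norm of $f$ (Section \ref{StabSec}).

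The outer frame of the argument, consisting of a gauge choice, an elliptic estimate and an interpolation inequality, is that of \cite{GL}. Passing from unmarked to marked information on geodesics of logarithmic length is also the strategy of \cite{DDMO}. The sliding step is a quantitative form of the higher rank trick of Katok--Spatzier \cite{KS}.

\subsection{The global problem}

Theorem \ref{Main} does not hold without the closeness assumption.

\begin{thm}\label{Example}
There is a closed, irreducible quotient $M$ of $\Hy^2\times\Hy^2$ with the following property. Let $g_{a,b}$ be the metric on $M$ obtained by multiplying the two hyperbolic metrics by $a,b>0$. Then $\Lp(M,g_{a,b})=\Lp(M,g_{b,a})$, but $g_{a,b}$ and $g_{b,a}$ are not isometric unless $a=b$.
\end{thm}

Isospectral pairs of higher rank manifolds go back to Spatzier \cite{Spatzier}. What is needed here is that both metrics live on one manifold, and that the number of primitive classes of each length agrees. We prove Theorem \ref{Example} in Section \ref{ExampleSec}, and in Section \ref{Final} we discuss what is left open.

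\section{Closed geodesics of a perturbed metric}\label{PerturbSec}

In this section, we compute to first order how the length of a family of closed geodesics splits. The letters $C,c$ denote positive constants that may change from line to line. They never depend on the perturbation $f$ or on the length $L$.

\subsection{Preliminaries}

Write $M=\Gamma\backslash X$ and $n=\dim M$, so that $n\geq4$. Let $G$ be the identity component of the isometry group of $X$, let $K$ be the stabilizer of a point $o$, and let $\fg=\fk\oplus\fp$ be the Cartan decomposition, with involution $\theta$. We identify $\fp$ with $T_oX$. Fix a maximal abelian subspace $\fa\subset\fp$, and put $A=\exp\fa$. For a root $\alpha$, let $\fg_\alpha$ be the root space and $m_\alpha$ its dimension. The group $\Gamma_0=\Gamma\cap G$ is a cocompact, irreducible lattice in $G$, and $M_0=\Gamma_0\backslash X$ is a finite normal cover of $M$. We normalize Haar measure so that $Y=\Gamma_0\backslash G$ has volume one, and we give $G$ a left-invariant Riemannian distance $d$.

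Let $W$ be the finite group of all orthogonal maps of $\fa$ that preserve the set of roots. A vector of $\fa$ is \textbf{generic} if its stabilizer in $W$ is trivial. Generic vectors are regular. A vector of $\fp$ is generic if it is $K$--conjugate to a generic vector of $\fa$.

\begin{lemma}\label{Hyperplane}
Every linear hyperplane in $\fp$ contains a generic vector.
\end{lemma}

\begin{proof}
The non-generic vectors form a $K$--invariant set of measure zero. The connected group $K$ fixes no non-zero vector in $\fp$, so it moves any hyperplane through a non-constant path of hyperplanes. The union of these has non-empty interior.
\end{proof}

Let $v\in\fa$ be a generic unit vector. We say that $\gamma\in\Gamma$ has \textbf{direction} $v$ and \textbf{length} $\ell>0$ if, for some $x\in G$, we have $\gamma xao=xa\exp(\ell v)o$ for all $a\in A$. As $v$ is regular, the flat $F=xAo$ is then the union of all the axes of $\gamma$. The centralizer of $\gamma$ in $\Gamma$ preserves $F$. It acts cocompactly on $F$, because only finitely many conjugates of $\gamma$ have an axis that meets a given compact set.

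By a tensor we always mean a symmetric $2$--tensor. For $p\in F$, let $c_p$ be the unit speed axis of $\gamma$ starting at $p$. For a tensor $f$ on $M$, put
\[ \langle f\rangle_p=\frac1\ell\int_0^\ell f(\dot c_p,\dot c_p)\,dt,\qquad \osc_\gamma(f)=\max_{p\in F}\langle f\rangle_p-\min_{p\in F}\langle f\rangle_p. \]
These numbers do not change when $\gamma$ is replaced by a positive power. Given a compact set $\cV\subset\fa$ of generic unit vectors, let $\osc(f;\cV,L)$ be the maximum of $\osc_\gamma(f)$ over the primitive $\gamma$ with direction in $\cV$ and length at most $L$. It is zero if there are no such $\gamma$.

\subsection{Splitting a single family}

The following is a reduction to the critical manifold, as in Weinstein \cite{Weinstein}, in which we keep track of the dependence on the length.

\begin{prop}\label{Reduction}
For each $\cV$, there is a constant $C_0$ with the following property. Let $\bar g\in\cS$ and $L\geq2$, and let $f$ be a tensor with $\norm f_{C^6}\leq\epsilon\leq e^{-C_0L}$. If $\gamma$ has direction in $\cV$ and length $\ell\leq L$, then $[\gamma]$ contains closed geodesics for $\bar g+f$, of lengths $\ell_-\leq\ell_+\leq2L$, such that
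\[ \ell_+^2-\ell_-^2\geq\ell^2\osc_\gamma(f)-e^{C_0L}\epsilon^2. \]
\end{prop}

\begin{proof}
We work on $X$, with the metrics $h_\tau=\bar g+\tau f$ for $0\leq\tau\leq1$. Norms and distances are taken with respect to $g_0$. The Levi-Civita connection of $h_\tau$ differs from that of $g_0$ by $O(\epsilon)$ in $C^5$. By Gronwall's inequality, on the ball of radius $3L$ in $T_pX$, the map $(\exp^{g_0}_p)^{-1}\circ\exp^{h_\tau}_p$ differs from the identity by at most $e^{CL}\epsilon$ in $C^3$. This includes derivatives with respect to $p$. We take $C_0$ larger than all the constants $C$ in this proof, and large enough for the smallness conditions below.

It follows that points $p,q$ at distance at most $2L$ are joined by a unique $h_\tau$--geodesic $\sigma_\tau\colon[0,1]\to X$ whose initial speed is less than $3L$. As a function of $(p,q,t)$, its velocity is within $e^{CL}\epsilon$ of that of $\sigma_0$ in $C^2$. Let $E_\tau(p,q)=\int_0^1h_\tau(\dot\sigma_\tau,\dot\sigma_\tau)\,dt$. The first variation formula gives $\partial_\tau E_\tau=\int_0^1f(\dot\sigma_\tau,\dot\sigma_\tau)\,dt$. Therefore the functions $D_\tau(p)=E_\tau(p,\gamma p)$, defined on the $1$--neighborhood of $F$, satisfy
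\begin{equation}\label{Displacement}
\norm{D_1-D_0}_{C^2}\leq e^{CL}\epsilon,\qquad D_1(p)-D_0(p)=\ell^2\langle f\rangle_p+O(e^{CL}\epsilon^2)\quad(p\in F).
\end{equation}

The function $D_0$ is the squared displacement of $\gamma$ for $\bar g$. It attains its minimum $\bar\ell^{\,2}\leq2\ell^2$ along $F$. Let $y$ be normal to $F$ at $p$, and let $J$ be the Jacobi field along $\sigma_0$ with end values $y$ and $d\gamma(y)$. This field is everywhere normal to $F$. If $v$ is the direction of $\gamma$, the second variation formula gives
\[ \mathrm{Hess}\,D_0(y,y)\geq\int_0^1\Big(\abs{J'}^2+\ell^2\min_\alpha\alpha(v)^2\,\abs J^2\Big)dt\geq c\abs y^2. \]
Here we used that $v\in\cV$ and that $\ell$ is at least the systole of $M$.

Now use normal coordinates $(p,y)$ around $F$. The third derivatives of $D_0$ are at most $e^{CL}$. By \eqref{Displacement}, the Hessian of $D_1(p,\cdot)$ is thus at least $c/2$ on a ball of radius $e^{-CL}$, while its gradient at $y=0$ is at most $e^{CL}\epsilon$. So $D_1(p,\cdot)$ has a unique critical point $y(p)$ in this ball. It is a $C^1$ function of $p$, and $\abs{y(p)}\leq e^{CL}\epsilon$. Consequently
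\[ \mathcal E(p):=D_1(p,y(p))=\bar\ell^{\,2}+\ell^2\langle f\rangle_p+O(e^{CL}\epsilon^2). \]
The function $\mathcal E$ is invariant under the centralizer of $\gamma$, so it has a maximum at some point $p_+$ and a minimum at some point $p_-$. The points $(p_\pm,y(p_\pm))$ are critical for $D_1$. At a critical point of $D_1$, the first variation formula says that $\dot\sigma_1(1)=d\gamma(\dot\sigma_1(0))$. Thus $\sigma_1$ projects to a closed geodesic for $\bar g+f$ in the class $[\gamma]$. The lengths $\ell_\pm=\mathcal E(p_\pm)^{1/2}$ satisfy the required bounds.
\end{proof}

\section{Short geodesics control the variance}\label{VarSec}

For a tensor $f$ on $M_0$ and a unit vector $v\in\fp$, define a function on $Y$ by $f_v(x)=f_{xo}(xv,xv)$. The function $v\mapsto\int_Yf_v$ is a $K$--invariant quadratic form, and it is the orthogonal projection of $f$ to the parallel tensors. We say that $f$ has \textbf{mean zero} if this projection vanishes. If a tensor on $M$ is orthogonal to the parallel tensors on $M$, then its lift to $M_0$ has mean zero, since the projection commutes with deck transformations.

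\subsection{Mixing and closing}

The action of $G$ on $Y$ has a strong spectral gap (see Kelmer--Sarnak \cite{KelS}), so Bj\"orklund--Einsiedler--Gorodnik \cite[Thm 1.1]{BEG} applies to it.

\begin{thm}[Exponential mixing]\label{Mixing}
There are $\beta>0$ and an integer $s\geq6$ such that, for $m\in\{2,3\}$, $\Psi\in C^s(Y^m)$ and $H_1,\dots,H_m\in\fa$,
\[ \Big|\int_Y\Psi(xe^{H_1},\dots,xe^{H_m})\,dx-\int_{Y^m}\Psi\Big|\leq C\exp\Big(-\beta\min_{i\neq j}\abs{H_i-H_j}\Big)\norm\Psi_{C^s}. \]
\end{thm}

The reference treats products of functions on $Y$. The statement above follows, after increasing $s$, by expanding $\Psi$ in products of Laplace eigenfunctions of the compact manifold $Y$.

When $v$ is understood, we write $a_t=\exp(tv)$. For $f\in C^s$ of mean zero, we define the \textbf{variance}
\[ \Var_v(f)=\int_\R\int_Yf_v(x)f_v(xa_t)\,dx\,dt=\lim_{T\to\infty}\frac1T\int_Y\Big(\int_0^Tf_v(xa_t)\,dt\Big)^2dx. \]
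It is non-negative, and it is a continuous, $K$--invariant function of $v$.

For the rest of this section, $\cV\subset\cV'$ are compact sets of generic unit vectors in $\fa$, and $\cV'$ is a neighborhood of $\cV$ in the unit sphere. We need a form of the closing lemma.

\begin{lemma}\label{Closing}
Let $v\in\cV$, let $L$ be large, and let $\eta$ be small. Suppose that $x\in G$ and $\gamma\in\Gamma_0$ satisfy $x^{-1}\gamma x=a_Lu$ with $d(u,1)\leq\eta$. Then $\gamma$ has a direction $v'\in\cV'$, a length $\ell$, and a flat $yAo$, such that
\[ \abs{\ell v'-Lv}\leq C\eta,\qquad d(xa_t,ya_t)\leq C\eta\quad(0\leq t\leq L). \]
Moreover, $\gamma$ is a positive power of a primitive element of $\Gamma$ with the same direction and the same flat.
\end{lemma}

\begin{proof}
Let $\mathfrak u^\pm$ be the sum of the $\fg_\alpha$ with $\pm\alpha(v)>0$, and let $\mathfrak z$ be the centralizer of $\fa$. Consider the map $\mathfrak u^-\times\mathfrak z\times\mathfrak u^+\to G$ given by
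\[ (P,Z,Q)\longmapsto\exp\big(P+\Ad(a_{-L})Q\big)\exp(Z)\exp\big(-\Ad(a_L)P-Q\big). \]
For large $L$, its derivative at $0$ is uniformly invertible, and its second derivatives near $0$ are uniformly bounded. So it takes the value $u$ at a point of size $O(\eta)$. Put $w=\exp(\Ad(a_L)P+Q)$ and $y=xw$. The equation $u=(a_{-L}wa_L)e^Zw^{-1}$ says that $y^{-1}\gamma y=a_Le^Z$. Since $\mathfrak z=\fa\oplus(\mathfrak z\cap\fk)$, the element $\gamma$ translates the flat $yAo$ by a vector $\ell v'=Lv+O(\eta)$. Also, for $0\leq t\leq L$, the element
\[ a_{-t}wa_t=\exp\big(\Ad(a_{L-t})P+\Ad(a_{-t})Q\big) \]
is within $O(\eta)$ of the identity.

Write $\gamma=\delta^j$ with $\delta\in\Gamma$ primitive and $j\geq1$. As $\delta$ commutes with $\gamma$, it acts on the flat as an isometry whose linear part fixes $v'$. This linear part lies in $W$, so it is trivial. Hence $\delta$ translates the flat by $\ell v'/j$.
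\end{proof}

\subsection{Sliding across a flat}

\begin{prop}\label{Sliding}
There is a $\beta'>0$ such that, for all $v\in\cV$, all large $L$, and all $C^s$ tensors $f$ on $M$ of mean zero,
\[ \Var_v(f)\leq Ce^{-\beta'L}\norm f_{C^s}^2+CL\,\norm f_{C^s}\osc(f;\cV',L+1). \]
\end{prop}

\begin{proof}
We may assume that $\norm f_{C^s}=1$. We use three small constants $1\gg\delta_1\gg\delta_2\gg\delta_3>0$, chosen in this order. As the rank is at least two, there is a unit vector $w\in\fa$ orthogonal to $v$. Put
\[ \eta=e^{-\delta_2L},\qquad b=\exp(\delta_3Lw),\qquad\phi=f_v,\qquad\Phi(x)=\phi(x)-\phi(xb). \]
Then $\int\Phi=0$ and $\norm\Phi_{C^s}\leq Ce^{C\delta_3L}$.

Following Margulis \cite{Margulis}, we use mixing to find almost closed orbits. Let $\omega\geq0$ be a smooth function on $G$ of integral one, supported in the $\eta$--ball around $1$, with $\norm\omega_{C^s}\leq C\eta^{-C}$. Define a function on $Y^2$ and a measure on $Y$ by
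\[ \mathcal K(x,y)=\sum_{\gamma\in\Gamma_0}\omega(x^{-1}\gamma y),\qquad d\mu(x)=\mathcal K(x,xa_L)\,dx. \]
The function $\mathcal K$ has integral one in each variable, and $\norm{\mathcal K}_{C^s}\leq Ce^{C\delta_2L}$. By Theorem \ref{Mixing},
\begin{equation}\label{Mass}
\mu(Y)\to1\quad\text{as }L\to\infty.
\end{equation}
Let $I(t)=\int\phi(x)\Phi(xa_t)\,d\mu(x)$. We evaluate $\int_0^LI(t)\,dt$ in two ways.

\smallskip
\underline{\textbf{Step 1:}} \textsl{Using closed geodesics.}
Lemma \ref{Closing} applies to every point $x$ in the support of $\mu$. It gives $d(xa_tb,yba_t)\leq C\eta e^{C\delta_3L}$ for $0\leq t\leq L$, and hence
\[ \int_0^L\Phi(xa_t)\,dt=L\big(\langle f\rangle_{yo}-\langle f\rangle_{ybo}\big)+O\big(L\eta e^{C\delta_3L}\big). \]
The two averages belong to a primitive element with direction in $\cV'$ and length at most $L+1$. Multiplying by $\phi(x)$ and integrating against $\mu$, we obtain
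\begin{equation}\label{Geometric}
\Big|\int_0^LI(t)\,dt\Big|\leq CL\osc(f;\cV',L+1)+CLe^{-\delta_2L/2}.
\end{equation}

\smallskip
\underline{\textbf{Step 2:}} \textsl{Using mixing.}
Put $R(t)=\int_Y\phi(x)\Phi(xa_t)\,dx$. For $0\leq t\leq\delta_1L$, apply Theorem \ref{Mixing} to $\Psi(x,y)=\phi(x)\Phi(xa_t)\mathcal K(x,y)$ and the vectors $0,Lv$. Since $\norm\Psi_{C^s}\leq Ce^{C\delta_1L}$, we get
\[ I(t)=R(t)+O(e^{-\beta L/2}). \]
For $(1-\delta_1)L\leq t\leq L$, use $\Psi(x,y)=\phi(x)\Phi(ya_{t-L})\mathcal K(x,y)$ instead. Since $\int\phi(x)\mathcal K(x,y)\,dx=\phi(y)+O(\eta)$, we get
\[ I(t)=R(t-L)+O(\eta)+O(e^{-\beta L/2}). \]
For the remaining $t$, use $\Psi(x,z,y)=\phi(x)\Phi(z)\mathcal K(x,y)$ and the vectors $0,tv,Lv$. This function has integral zero and norm at most $Ce^{C\delta_2L}$, so $I(t)=O(e^{-\beta\delta_1L/2})$. Altogether,
\[ \int_0^LI(t)\,dt=\int_{-\delta_1L}^{\delta_1L}R(t)\,dt+O(e^{-cL}). \]
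Finally, $\abs{tv+\delta_3Lw}\geq\delta_3L$ for every $t$, so $\int\phi(x)\phi(xa_tb)\,dx=O(e^{-\beta\delta_3L})$. The integral of $R$ above is therefore $\Var_v(f)+O(e^{-cL})$. Comparison with \eqref{Geometric} finishes the proof.
\end{proof}

We also record the well-known fact that was used in the introduction.

\begin{cor}\label{Dense}
The directions of primitive elements are dense in the unit sphere of $\fa$. In particular, a parallel tensor is determined by its values on finitely many of these directions.
\end{cor}

\begin{proof}
For any generic $v$, the measure $\mu$ is non-zero for large $L$ by \eqref{Mass}. Lemma \ref{Closing} then gives directions tending to $v$. Parallel tensors correspond to $K$--invariant quadratic forms on $\fp$, and these are determined by their restrictions to $\fa$.
\end{proof}

\section{The variance controls the tensor}\label{StabSec}

In this section, we work on $M_0$ and write $\norm{\cdot}_r$ for the norm of the Sobolev space $H^r$. Our goal is the following estimate.

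\begin{prop}\label{Stability}
There is a compact set $\cV\subset\fa$ of generic unit vectors such that
\[ \norm f_{-1/2}^2\leq C\max_{v\in\cV}\Var_v(f) \]
for every divergence free $C^s$ tensor $f$ of mean zero.
\end{prop}

\subsection{Tensors of zero variance}

The unit tangent bundle of $M_0$ is $(Y\times S)/K$, where $S$ is the unit sphere of $\fp$. A function $u$ on it is a sum of fiberwise spherical harmonics $u_m$. The geodesic vector field splits as $\mathbf X=\mathbf X_++\mathbf X_-$, where $\mathbf X_\pm$ changes the degree by $\pm1$. We use the following inequality of Paternain--Salo--Uhlmann \cite[\S5]{PSU}. It holds on every closed, non-positively curved manifold of dimension at least four:
\begin{equation}\label{Beurling}
\norm{\mathbf X_-u_m}_{L^2}\leq\norm{\mathbf X_+u_m}_{L^2}\qquad(m\geq1).
\end{equation}
By density, it holds whenever $u_m$ is of class $H^1$.

\begin{lemma}\label{Injective}
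Let $f$ be a smooth, divergence free tensor of mean zero. If $\Var_v(f)=0$ for every generic $v$, then $f=0$.
\end{lemma}

\begin{proof}
Fix a generic unit vector $v\in\fa$, and view elements of $\fg$ as vector fields on $Y$. Let $\phi$ be a smooth function on $Y$ with $\int\phi=0$. Its correlation function $r(t)=\int\phi(x)\phi(xa_t)\,dx$ decays exponentially. If $\int_\R r=0$, then
\[ \Big\|\int_0^T\phi(\cdot\,a_t)\,dt\Big\|_{L^2}^2=\int_{-T}^T(T-\abs t)\,r(t)\,dt\leq C\norm\phi_{C^s}^2. \]
In that case the two integrals
\begin{equation}\label{Primitive}
-\int_0^\infty\phi(\cdot\,a_t)\,dt,\qquad\int_{-\infty}^0\phi(\cdot\,a_t)\,dt,
\end{equation}
which converge as distributions by mixing, have $L^2$ norm at most $C\norm\phi_{C^s}$. Both have mean zero, and both have derivative $\phi$ along $v$. As the flow $a_t$ is ergodic, they are equal.

We apply this to $\phi=f_v$, and call the resulting function $U_v$. Let us bound its derivatives. Let $w\in\fa$. The equality of the integrals \eqref{Primitive} says that $\int_\R f_v(\cdot\,a_t)\,dt=0$. Differentiating along $w$ gives the same identity for $wf_v$. So the previous paragraph applies to $\phi=wf_v$, and $\norm{wU_v}_{L^2}\leq C\abs w$. In this proof $C$ may depend on $f$, but not on $v$.

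Next let $E\in\fg_\alpha$ be a unit vector. If $\alpha(v)>0$, the first formula in \eqref{Primitive} gives
\[ EU_v=-\int_0^\infty e^{-t\alpha(v)}(Ef_v)(\cdot\,a_t)\,dt. \]
The function $Ef_v$ has mean zero, so its correlation function is integrable, and $\norm{EU_v}_{L^2}^2\leq C/\abs{\alpha(v)}$. If $\alpha(v)<0$, the second formula gives the same bound. The space $\fp$ is spanned by $\fa$ and the vectors $E-\theta E$. Hence, for an orthonormal basis $(Z_i)$ of $\fp$,
\begin{equation}\label{Horizontal}
\sum_i\norm{Z_iU_v}_{L^2}^2\leq C\sum_\alpha\abs{\alpha(v)}^{-1}.
\end{equation}

The formulas \eqref{Primitive} define $u(x,v)=U_v(x)$ for all generic $v\in S$. This function is $K$--invariant, so it is an $L^2$ function on the unit tangent bundle, and $\mathbf Xu=f(v,v)$. In polar coordinates, the measure on $S$ has density proportional to $\prod_{\alpha>0}\abs{\alpha(v)}^{m_\alpha}$. The right side of \eqref{Horizontal} is therefore integrable, and the horizontal derivative $\nabla u$ lies in $L^2$. Since $\nabla$ commutes with the projections to spherical harmonics, $\sum_m\norm{\nabla u_m}^2_{L^2}<\infty$. In particular, $\norm{\mathbf X_+u_m}_{L^2}\to0$.

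We finish with the argument of Guillemin--Kazhdan \cite{GK}. The function $f(v,v)$ has degree at most two, so $\mathbf X_+u_m+\mathbf X_-u_{m+2}=0$ for $m\geq2$. By \eqref{Beurling}, $\norm{\mathbf X_+u_m}_{L^2}\leq\norm{\mathbf X_+u_{m+2}}_{L^2}$. Hence $\mathbf X_+u_m=0$ for $m\geq2$, and then $\mathbf X_-u_m=0$ as well. Taking even parts, we find that $f(v,v)=\mathbf Xu_1$. This says that $f$ is the symmetrized covariant derivative of an $H^1$ one-form. As $f$ is divergence free, it is orthogonal to itself.
\end{proof}

\subsection{The variance as an elliptic operator}

Let $\chi\colon S\to[0,1]$ be smooth, even and $K$--invariant, with support in the generic vectors. We also regard $\chi$ as a function on the unit tangent bundle. For $f$ of mean zero, put
\[ Q_\chi(f)=\int_S\chi(v)\Var_v(f)\,dv. \]
Choose a partition of unity $1=\sum_{j\geq0}\psi_j$ on $\R$ by even functions, with derivatives of each order bounded uniformly in $j$. We require that $\psi_0=1$ near $0$ and that $\psi_0$ is supported below the injectivity radius. For $j\geq1$, we require that $\psi_j$ is supported where $c\leq\abs t$ and $\big|\abs t-j\big|\leq1$. Let $c_v$ be the geodesic with initial vector $v$, and define
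\[ N_jf(p)=\int_{S_pM_0}\chi(v)\,v\otimes v\int_\R\psi_j(t)f(\dot c_v(t),\dot c_v(t))\,dt\,dv. \]
With the volume of $M_0$ normalized to be one, we have $Q_\chi(f)=\sum_j\langle N_jf,f\rangle$.

The operator $N_0$ is a local, weighted normal operator of the geodesic ray transform. It is a classical pseudodifferential operator of order $-1$, whose principal symbol is the quadratic form
\begin{equation}\label{Symbol}
h\longmapsto\frac{2\pi}{\abs\xi}\int_{S_pM_0\cap\xi^\perp}\chi(v)\,h(v,v)^2\,dv;
\end{equation}
see Stefanov--Uhlmann \cite{SU}, and \cite{FSU} for weights. Let $\Pi$ be the orthogonal projection to the tensors of mean zero. Note that $1-\Pi$ is a smoothing operator of finite rank.

\begin{lemma}\label{Smoothing}
For each $r>0$, the series $\sum_{j\geq1}N_j\Pi$ converges in the norm of operators $H^{-r}\to H^r$.
\end{lemma}

\begin{proof}
By Theorem \ref{Mixing} and the Sobolev embedding, $N_j\Pi$ has norm at most $Ce^{-\beta j}$ from $H^{s+n}$ to $H^{-s-n}$. By interpolation, it suffices to show that, for each even integer $r>0$, the operators $N_j\colon H^{-r}\to H^r$ are bounded uniformly in $j\geq1$.

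For $p,q\in X$, let $H=H(p,q)$ be the vector-valued distance, which lies in the closure of the positive Weyl chamber $\fa^+$. Let $\varrho=\abs H$ be the usual distance. Changing variables by the exponential map, we see that $N_j$ is given on $X$ by the kernel
\[ 2\,\psi_j(\varrho)\,\chi(H/\varrho)\,\Theta(H)\,(\nabla_p\varrho)^{\otimes2}\otimes(\nabla_q\varrho)^{\otimes2},\qquad\Theta(H)=\varrho^{1-n}\prod_{\alpha>0}\Big(\frac{\alpha(H)}{\sinh\alpha(H)}\Big)^{m_\alpha}. \]
On its support, $\alpha(H)\geq c$ for all positive roots.

We claim that, in this region, the covariant derivatives of $H(p,q)$ of each positive order are bounded. They are derivatives of the function $k_1e^Hk_2\mapsto H$ along left-invariant and right-invariant vector fields on $G$. For $E\in\fg_\alpha$, we have
\[ E-\theta E=\coth\alpha(H)\,(E+\theta E)-\frac1{\sinh\alpha(H)}\Ad(e^{-H})(E+\theta E). \]
Since $E+\theta E\in\fk$, this shows that a left-invariant field lifts to a vector field on $K\times\fa^+\times K$ whose coefficients, with all their derivatives, are bounded in our region. The same holds for right-invariant fields, by symmetry. This proves the claim.

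Each derivative of $\Theta$ is $O(\Theta)$ in this region. So each covariant derivative of the kernel is $O(\Theta(H))$ and is supported where $\abs{\varrho-j}\leq1$. Undoing the change of variables, the integral of this bound in either variable is at most
\[ C\int_{\{Z\in\fp\,:\,\abs{\abs Z-j}\leq1\}}\abs Z^{1-n}\,dZ\leq C. \]
By Schur's test, $(1+\nabla^*\nabla)^{r/2}N_j(1+\nabla^*\nabla)^{r/2}$ is bounded on $L^2(M_0)$, uniformly in $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Stability}]
Choose weights $\chi_1\leq\chi_2\leq\cdots$ as above, so that the open sets $\{\chi_i>0\}$ exhaust the generic unit vectors. By Lemma \ref{Hyperplane} and compactness, we may assume that $\{\chi_1>0\}$ meets every hyperplane.

Fix $\chi=\chi_i$. By Lemma \ref{Smoothing}, $N=N_0+\sum_{j\geq1}N_j\Pi$ is a pseudodifferential operator with principal symbol \eqref{Symbol}. It is symmetric and commutes with $\Pi$. So $Q_\chi(f)=\langle Nf,f\rangle$ extends to a continuous, non-negative quadratic form on the mean zero tensors in $H^{-1/2}$.

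If \eqref{Symbol} vanishes at $h$, then $h(v,v)=0$ on an open subset of $\xi^\perp$, and hence on all of $\xi^\perp$. If also $h(\xi,\cdot)=0$, then $h=0$. It follows that the operator
\[ N+\dv^*(1+\nabla^*\nabla)^{-3/2}\dv \]
has order $-1$ and a positive definite principal symbol. Let $\mathcal H$ be the space of divergence free tensors of mean zero in $H^{-1/2}$. G{\aa}rding's inequality gives
\begin{equation}\label{Garding}
Q_\chi(f)\geq c\norm f_{-1/2}^2-C\norm f_{-1}^2\qquad(f\in\mathcal H).
\end{equation}
Thus the space $\mathcal N_i=\{f\in\mathcal H:Q_{\chi_i}(f)=0\}$ is finite dimensional. Its elements satisfy $Nf=0$, by non-negativity, so they are smooth by ellipticity.

The spaces $\mathcal N_i$ decrease with $i$, and their intersection is zero by Lemma \ref{Injective}. Hence $\mathcal N_i=0$ for some $i$, and we take $\chi=\chi_i$. Suppose that $Q_\chi$ tended to zero along a sequence of unit vectors in $\mathcal H$. A weak limit would be non-zero by \eqref{Garding} and Rellich's lemma, and it would lie in $\mathcal N_i$ by lower semicontinuity. So $Q_\chi(f)\geq c\norm f_{-1/2}^2$ on $\mathcal H$. The proposition follows, with $\cV=\fa\cap\operatorname{supp}\chi$.
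\end{proof}

\section{Proof of Theorem \ref{Split}}\label{ProofSec}

We begin with the usual choice of gauge, which goes back to Ebin \cite{Ebin}.

\begin{lemma}\label{Slice}
Let $k\geq2$. If $g$ is sufficiently $C^{k+2}$--close to $g_0$, then there is a $C^{k+1}$ diffeomorphism $\varphi$, isotopic to the identity, with $\varphi^*g=\bar g+f$. Here $\bar g\in\cS$, and $f$ is divergence free and has mean zero. Moreover, $\norm f_{C^k}\to0$ as $g\to g_0$ in $C^{k+2}$.
\end{lemma}

\begin{proof}
For a vector field $V$, let $\varphi_V(p)=\exp_pV(p)$. Near $(0,g_0)$, the map $(V,g)\mapsto\dv(\varphi_V^*g)$ is $C^1$ from $C^{k+1,1/2}\times C^{k+2}$ to $C^{k-1,1/2}$. Its derivative in $V$ at $(0,g_0)$ is the self-adjoint elliptic operator $V\mapsto\dv(\mathcal L_Vg_0)$, whose kernel consists of the Killing fields. There are none, as the Ricci curvature is negative. The implicit function theorem gives a small $V$ for which $\varphi_V^*g$ is divergence free. Let $\bar g$ be the orthogonal projection of $\varphi_V^*g$ to the parallel tensors, and let $f$ be the remainder.
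\end{proof}

\begin{proof}[Proof of Theorem \ref{Split}]
Take $\cV$ from Proposition \ref{Stability}, and fix a compact neighborhood $\cV'$ of it among the generic unit vectors. Let $C_0$ be the constant of Proposition \ref{Reduction} for $\cV'$, and let $\beta'$ be as in Proposition \ref{Sliding}. Put
\[ \kappa'=\min\Big\{\frac\kappa4,\frac1{4C_0}\Big\},\qquad\tau=\min\Big\{\frac{\beta'\kappa'}2,\frac14\Big\}. \]
Choose $k>s+n$ so large that $\vartheta=(k-s-n)/(k+\frac12)$ satisfies $\vartheta(1+\tau)\geq1$. We will show that a small $C^{k+2}$--neighborhood of $g_0$ has the required property.

Write $\varphi^*g=\bar g+f$ as in Lemma \ref{Slice}, and set
\[ \epsilon=\norm f_{C^s},\qquad L=\kappa'\log(1/\epsilon). \]
We have $0<\epsilon(g)\leq C\epsilon$. In a small enough neighborhood, $L$ is large, $\epsilon\leq e^{-C_0(L+1)}$, and $2(L+1)\leq\kappa\log(1/\epsilon(g))$.

Suppose that the conclusion of the theorem fails for $g$. Then $\ell_+=\ell_-$ in Proposition \ref{Reduction}, for every primitive $\gamma$ with direction in $\cV'$ and length at most $L+1$. Therefore
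\[ \osc(f;\cV',L+1)\leq Ce^{C_0L}\epsilon^2\leq C\epsilon^{7/4}. \]
Propositions \ref{Stability} and \ref{Sliding} now give
\[ \norm f_{-1/2}^2\leq C\epsilon^{2+\beta'\kappa'}+CL\epsilon^{11/4}\leq C\epsilon^{2+2\tau}. \]
By the Sobolev embedding and interpolation,
\[ \epsilon\leq C\norm f_{s+n}\leq C\norm f_{-1/2}^{\vartheta}\norm f_{k}^{1-\vartheta}\leq C\epsilon\,\norm f_{C^k}^{1-\vartheta}. \]
Since $\epsilon>0$, this is impossible when $\norm f_{C^k}$ is small.
\end{proof}

\section{Two isospectral metrics on one manifold}\label{ExampleSec}

In this section, we prove Theorem \ref{Example} by a variant of Sunada's method \cite{Sunada}. Centralizers need not be cyclic in higher rank, so we need permutation actions that agree on all abelian subgroups. We use the pairs of icosahedral subgroups studied by Scott \cite{Scott}.

\subsection{Preliminaries}

Let $p\equiv29\pmod{40}$ be prime, and let $P_p=\PSL(2,\F_p)$. By Dickson's classification \cite{Dickson}, $P_p$ has two conjugacy classes of subgroups isomorphic to $A_5$, and they are exchanged by the elements of $\PGL(2,\F_p)\setminus P_p$. Choose representatives $H_p^+$ and $H_p^-$.

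\begin{lemma}\label{Gassmann}
The sets $P_p/H_p^+$ and $P_p/H_p^-$ are isomorphic as $Z$--sets, for every abelian subgroup $Z<P_p$.
\end{lemma}

\begin{proof}
By Burnside's theorem on marks, it suffices to show that each abelian subgroup $D$ fixes the same number of points in the two sets. If $D$ fixes a point in either, then it embeds in $A_5$. So it is cyclic of order $1$, $2$, $3$ or $5$, or it is a Klein four-group. Cyclic subgroups of $P_p$ of a given order are conjugate. So are the Klein four-groups, which are Sylow subgroups because $p\equiv5\pmod8$. Thus $\PGL(2,\F_p)$ preserves the $P_p$--conjugacy class of $D$, and the two numbers agree.
\end{proof}

Let $B_0$ be the quaternion algebra over $\Q$ ramified exactly at $11$ and $19$, with a maximal order $\mathcal O_0$. Let $E=\Q(\sqrt5)$, with Galois involution $\sigma$. Both $11$ and $19$ split in $E$, so $B=B_0\otimes E$ is a division algebra. Put $\mathcal O=\mathcal O_0\otimes\mathcal O_E$, and let $\Lambda$ be the group of elements of reduced norm one in $1+3\mathcal O$. It is torsion free. Using $B_0\otimes\R\cong\mathrm M(2,\R)$ and the two real places of $E$, we regard $\Lambda$ as a cocompact, irreducible lattice in $\PSL(2,\R)^2$. The involution $\sigma$ preserves $\Lambda$, and it is induced by exchanging the factors of $X=\Hy^2\times\Hy^2$. Let $n_0$ be the index of $\Lambda$ in its normalizer in $\PGL(2,\R)^2$, which is finite.

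Choose $m$ with $2^m>n_0$, and $m$ distinct primes $p\equiv29\pmod{40}$. They split in $E$, giving $2m$ primes $\mathfrak q$ of $E$. Fix isomorphisms $\mathcal O_0\otimes\Z_p\cong\mathrm M(2,\Z_p)$. By strong approximation, reduction maps $\Lambda$ onto $\prod_{\mathfrak q}P_p$, and $\sigma$ exchanges the two factors above each $p$. For a sign vector $e=(e_{\mathfrak q})\in\{\pm\}^{2m}$, let $\Gamma_e<\Lambda$ be the preimage of $\prod_{\mathfrak q}H_p^{e_{\mathfrak q}}$, and let $M_e=\Gamma_e\backslash X$. Exchanging the factors of $X$ gives an isometry
\begin{equation}\label{Swap}
(M_e,g_{b,a})\cong(M_{\sigma e},g_{a,b}).
\end{equation}

\subsection{Proof of Theorem \ref{Example}}

By \eqref{Swap}, the theorem follows from the next two lemmas.

\begin{lemma}
The multiset $\Lp(M_e,g_{a,b})$ does not depend on $e$.
\end{lemma}

\begin{proof}
The centralizer in $\Lambda$ of a non-trivial element is a torsion free group of units in a quadratic extension of $E$, so it is free abelian. Hence each non-trivial element is a positive power of a unique primitive element $\delta$ of $\Lambda$. Sending $\delta$ to its least positive power in $\Gamma_e$ is a $\Gamma_e$--equivariant bijection onto the primitive elements of $\Gamma_e$.

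The primitive classes of $\Gamma_e$ therefore correspond to pairs consisting of a primitive class $[\delta]$ of $\Lambda$ and an orbit of the centralizer $Z(\delta)$ on $\Lambda/\Gamma_e$. The length of such a class is $j$ times the length of $\delta$, where $j$ is the common size of the $\langle\delta\rangle$--orbits inside the given orbit. Now $\Lambda/\Gamma_e=\prod_{\mathfrak q}P_p/H_p^{e_{\mathfrak q}}$. By Lemma \ref{Gassmann}, applied to each factor, its isomorphism type as a $Z(\delta)$--set does not depend on $e$.
\end{proof}

\begin{lemma}
There is an $e$ such that $(M_e,g_{a,b})$ and $(M_{\sigma e},g_{a,b})$ are not isometric for any $a\neq b$.
\end{lemma}

\begin{proof}
When $a\neq b$, the isometry group of $(X,g_{a,b})$ is $\PGL(2,\R)^2$. So an isometry from $M_e$ to $M_{e'}$ gives an element of this group that conjugates $\Gamma_e$ to $\Gamma_{e'}$. It commensurates $\Lambda$, and hence is represented by some $x\in B^\times$ (see Borel \cite{Borel}). Then $x$ conjugates $\pm\Gamma_e$ to $\pm\Gamma_{e'}$, and likewise for their closures in the finite adelic points.

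At each of our primes $\mathfrak q$, these closures are the preimages in $\SL(2,\Z_p)$ of subgroups $H_p^\pm$. They act absolutely irreducibly modulo $p$, so each spans $\mathrm M(2,\Z_p)$. Thus $x$ normalizes $\mathrm M(2,\Z_p)$, and lies in $\Q_p^\times\GL(2,\Z_p)$ at $\mathfrak q$. The closure of $\pm\Lambda$ is the product of the closure of $\pm\Gamma_e$, or of $\pm\Gamma_{e'}$, with $\prod_{\mathfrak q}\SL(2,\Z_p)$. So $x$ normalizes $\pm\Lambda$.

Let $\mathrm{sgn}(x)\in\{\pm\}^{2m}$ be the image of $x$ in $\prod_{\mathfrak q}\PGL(2,\F_p)/P_p$. Then $e'=\mathrm{sgn}(x)\,e$. The vector $\mathrm{sgn}(x)$ depends only on the class of $x$ in the normalizer modulo $\Lambda$, so it takes at most $n_0$ values. On the other hand, the product $e\cdot\sigma e$ takes $2^m>n_0$ values. We choose $e$ so that $e\cdot\sigma e$ is not of the form $\mathrm{sgn}(x)$.
\end{proof}

\begin{rem}
The metrics $g_{a,b}$ and $g_{b,a}$ both tend to $g_{1,1}$ as $a,b\to1$. So the neighborhood in Theorem \ref{Main} cannot be chosen uniformly in $g_0$. Also, two arbitrary metrics near $g_0$ with the same primitive length spectrum need not be isometric.
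\end{rem}

\section{Final remarks}\label{Final}

\subsection{Multiplicities}

The proof of Theorem \ref{Main} counts lengths, so it depends on multiplicities. It is not sensitive to how they are defined, provided that a primitive class contributes once for $g_0$, and at least once for each of its lengths for $g$. For instance, one may count the connected components of the set of closed geodesics in each class. Our argument does not apply to the bare set of lengths, or to the spectrum in which only the shortest geodesic of each class is kept.

\subsection{Global questions}

Both metrics in Theorem \ref{Example} are locally symmetric, and the construction needs a reducible universal cover. The part of the global problem that we leave open is the following.

\smallskip
\underline{\textbf{Question A.}} \textsl{Let $g$ be any Riemannian metric on $M$ with $\Lp(M,g)=\Lp(M,g_0)$. Must $g$ be locally symmetric?}

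\smallskip
Theorem \ref{Split} suggests a second question. A positive answer would extend the theorem of Gromov and Eberlein to all metrics without conjugate points.

\smallskip
\underline{\textbf{Question B.}} \textsl{Let $g$ be a Riemannian metric on $M$ for which any two freely homotopic closed geodesics have the same length. Must $g$ be locally symmetric?}

\end{document}
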